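\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\bpf}[1][Proof]{\noindent{\sc #1: }}
\newcommand{\epf}{\hfill$\Box$\smallskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Pp}{\mathsf P}
\newcommand{\Qq}{\mathsf Q}
\newcommand{\E}{\mathsf E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ONE}{\mathbf 1}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Rc}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Burgers equation with long-range forcing]{Scaling exponents for the inviscid Burgers equation with long-range correlated kick forcing}
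\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the inviscid Burgers equation on $\R^d$ driven by independent kicks whose potential has spatial covariance of order $|x|^{-\theta}$. Medina, Hwa, Kardar and Zhang predicted exact scaling exponents for such forcing. We prove their prediction, with upper and lower bounds that agree up to constants, for $0<\theta<\theta_d$. The threshold $\theta_d$ is positive in every dimension and tends to the largest possible value $2$ as $d\to\infty$. The optimal action over time $n$ fluctuates by $n^{(2-\theta)/(4+\theta)}$, minimizers wander by $n^{3/(4+\theta)}$, and in the long run the velocity potential has increments of order $|x|^{(2-\theta)/3}$. These fluctuations are below the reach of standard concentration inequalities. We obtain them by an induction on scales based on Galilean invariance.
\end{abstract}
\maketitle

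\section{Introduction}

The inviscid Burgers equation with potential forcing,
\[
\partial_t u+(u\cdot\nabla)u=\nabla F,\qquad u=\nabla U,
\]
is one of the few nonlinear models of a randomly stirred fluid that can be studied rigorously, see~\cite{BeK}. The velocity potential solves $\partial_tU+|\nabla U|^2/2=F$, and the Lax--Oleinik formula expresses it as the least action of a path. Thus the statistics of the flow are governed by optimal paths in a random potential.

Stationary solutions were constructed on the circle and the torus in~\cite{EKMS} and~\cite{IK}. On the real line they were constructed by Bakhtin, Cator and Khanin~\cite{BCK} for Poissonian forcing and by Bakhtin~\cite{Bak} for kicks. Both papers on the line rest on two estimates. The optimal action over time $n$ differs from a linear function by at most $n^{1/2+o(1)}$, and minimizers differ from straight lines by at most $n^{3/4+o(1)}$. These bounds suffice for the One Force --- One Solution principle, but they are not expected to be sharp. To find the true orders $n^\chi$ and $n^\xi$, and the order $|x|^{\chi/\xi}$ of the increments of $U$, is the KPZ problem. Its place in the theory is discussed in~\cite{BaK}.

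For short-range forcing and $d\ge2$, there is no accepted conjecture for the values of $\chi$ and $\xi$. The situation is different if the covariance of $F$ decays like $|x|^{-\theta}$. The part of the potential with wavelength $w$ contributes a random amount of order $(nw^{-\theta})^{1/2}$ to the action, while a displacement by $w$ costs $w^2/n$. Balancing the two gives
\begin{equation}\label{eq:exponents}
\chi=\frac{2-\theta}{4+\theta},\qquad \xi=\frac{3}{4+\theta},\qquad \frac{\chi}{\xi}=\frac{2-\theta}{3}.
\end{equation}
Medina, Hwa, Kardar and Zhang~\cite{MHKZ} derived these values by a renormalization group computation. They are believed to be exact whenever they exceed the short-range exponents, see~\cite{JTF}. For $d=1$ this means $\theta<1/2$. The replica method of M\'ezard and Parisi~\cite{MP} gives~\eqref{eq:exponents} for all $\theta<2$ in the limit $d\to\infty$.

The closest rigorous results are the following. Lacoin~\cite{Lac1} proved the lower bound $3/(4+\theta)$ for the wandering exponent of a Brownian polymer in a Gaussian potential of this type, with the upper bound $3/4$. In~\cite{Lac2} he found the wandering exponent in some cases of a different model, with Poissonian traps of unbounded size. Dembin, Elboim and Peled~\cite{DEP} determined the exponents for fractional Brownian potentials, which correspond to $-2<\theta<0$. Their work builds on~\cite{DEHP}, and the Brownian case is studied further in~\cite{OPW}.

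For $\theta<0$ we have $\chi>1/2$, and Gaussian concentration gives the right order. For $\theta>0$ it does not. The action of a fixed path has variance of order $n$, coming mostly from the shortest wavelengths, whereas~\eqref{eq:exponents} asserts that the optimal action has variance $n^{2\chi}\ll n$. The method of~\cite{BKS} improves Kesten's linear variance bound~\cite{Kes93} by a logarithm only. A small power has recently been gained for rotationally invariant first-passage percolation by Basu, Sidoravicius and Sly~\cite{BSS}, see also Armstrong and Bou-Rabee~\cite{AB}. We know of no published upper bound matching~\eqref{eq:exponents} for any $\theta>0$.

\smallskip

In this paper we prove~\eqref{eq:exponents}, without logarithmic corrections, for $0<\theta<\theta_d$, where $\theta_d>0$ for all $d$ and $\theta_d\to2$ as $d\to\infty$. In particular, the exponents are identified for an interval of values of $\theta$ in each of the dimensions $1$, $2$ and $3$, and for any given $\theta<2$ in all sufficiently high dimensions.

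We assume that the action fluctuates by at most $\Lambda t^\chi$ over times $t\le n/2$ and deduce the same for time $n$. If $\Lambda$ is large, then Gaussian isoperimetry shows that wavelengths above $n^\xi$ are negligible in this step. The rest of the potential has a range of dependence much smaller than the transversal scale allowed by the hypothesis. The task is to show that this rest cannot sustain the growth rate $t^\chi$, and we do this in two ways.

If $\chi$ is close to $1/2$, then such growth forces the action to be nearly an additive function of the kicks in consecutive time intervals. Its tails are then as heavy as Gaussian ones. This is impossible, because a path can avoid a bad region by many independent routes.

If $d$ is large, we study the event that the action is unusually small. When this event depends strongly on two nearby time intervals, a small random Galilean shear between them makes it much more likely at almost no cost. When it depends strongly only on isolated intervals, these can be erased. So the event cannot have been very rare.

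Several ingredients come from earlier work. Multiscale arguments are central to~\cite{BSS}, and an induction on an exponential moment is used in~\cite{AB}. The use of shear invariance follows~\cite{BCK}, \cite{Bak} and~\cite{DEHP}. Independent routes appear in~\cite{Kes86}, and our first moment bound is in the spirit of~\cite{Ale}. The second moment computation is modeled on the proof of the spread lemma of~\cite{FKNP} given in~\cite{MNSZ}. The lower bounds follow the ideas of~\cite{NP} and~\cite{Lac1}.

\section{The setting}

Let $d\ge1$ and $\theta\in(0,2)$, and define $\chi\in(0,1/2)$ and $\xi$ by~\eqref{eq:exponents}. Note that
\[
2\xi=1+\chi,\qquad 1-\theta\xi=2\chi .
\]
At time $k\in\Z$ the function $F(k,\cdot)$ is added to the velocity potential, and between these times there is no forcing. The fields $F(k,\cdot)$ are i.i.d., and $F=F^{\rm s}+F^{\rm g}$ is a sum of two independent parts.

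The short-range part $F^{\rm s}(0,\cdot)$ is any continuous stationary field with the following two properties. For some $r_0\ge1$, its restrictions to any two sets at distance at least $r_0$ are independent. For some $c_0>0$,
\[
\E\exp\Bigl(c_0\sup_{|x|\le1}|F^{\rm s}(0,x)|\Bigr)<\infty .
\]
For example, $F^{\rm s}$ may be zero, or the shot noise of~\cite{Bak}.

The long-range part $F^{\rm g}(0,\cdot)$ is a smooth centered stationary Gaussian field with covariance
\begin{equation}\label{eq:cov}
R(x)=\int_1^\infty(\phi*\phi)(x/s)\,s^{-1-\theta}\,ds ,
\end{equation}
where $\phi\ge0$ is a nonzero smooth radial function supported in $\{|x|<1/2\}$. Then $0<R\le R(0)$, and $R(x)$ is a constant multiple of $|x|^{-\theta}$ for $|x|\ge1$. For $r\ge r_0$, splitting the integral at $s=r$ gives
\begin{equation}\label{eq:split}
F=\omega+\zeta
\end{equation}
with independent $\omega$ and $\zeta$. The field $\omega(k,\cdot)$ has range of dependence $r$, and $\zeta(k,\cdot)$ is Gaussian with covariance $r^{-\theta}R(x/r)$.

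For integers $s<t$, the optimal action is
\[
A^{s,t}(x,y)=\min_{\gamma_s=x,\ \gamma_t=y}\ \sum_{k=s}^{t-1}\Bigl(\tfrac12|\gamma_{k+1}-\gamma_k|^2+F(k,\gamma_k)\Bigr).
\]
The velocity potential at time $n$ of a fluid that is at rest at time $0$ is
\[
U_n(x)=\min_yA^{0,n}(y,x),\qquad U_0=0.
\]
By Lemma~\ref{lem:finite}, these minima are attained. If there are several minimizers, we take the lexicographically first. By the same lemma and subadditivity,
\[
\alpha=\lim_{n\to\infty}\frac{\E A^{0,n}(0,0)}n=\inf_n\frac{\E A^{0,n}(0,0)}n
\]
is finite. The basic symmetry is \emph{shear invariance}: for any nonrandom sequence $(a_k)$ in $\R^d$, the field $F(k,x+a_k)$ has the same law as $F(k,x)$. This also holds for the pair $(\omega,\zeta)$.

\section{Main results}

\begin{theorem}\label{thm:main}
There are numbers $\theta_d\in(0,2)$, depending only on $d\ge1$ and satisfying
\[
2-\theta_d=O\bigl((\ln d)^{-1/5}\bigr),\qquad d\to\infty,
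\]
such that the following holds for $0<\theta<\theta_d$. Let $\Ac_n$ be either $A^{0,n}(0,0)$ or $U_n(0)$, and let $\gamma$ be the corresponding minimizer. There are $c,C>0$ such that for all $n\ge1$ and $u>0$,
\begin{gather}
\Pp\{|\Ac_n-\alpha n|>un^\chi\}\le Ce^{-cu},\label{eq:main1}\\
cn^{2\chi}\le\Var\Ac_n\le Cn^{2\chi},\label{eq:main2}\\
\Pp\Bigl\{\max_k|\gamma_k|>un^\xi\Bigr\}\le Ce^{-cu^2},\label{eq:main3}
\end{gather}
and for all $\eps\ge n^{-\xi}$,
\begin{equation}\label{eq:main4}
\Pp\Bigl\{\max_k|\gamma_k|\le\eps n^\xi\Bigr\}\le C\eps^{\theta/2}.
\end{equation}
\end{theorem}

By shear invariance, the same estimates hold for $A^{0,n}(x,y)-|y-x|^2/(2n)$ and for the deviation of its minimizer from the straight line. The next theorem gives the third exponent, which describes the flow after a long time.

\begin{theorem}\label{thm:rough}
Let $0<\theta<\theta_d$ and
\[
\Sigma_N(x)=\frac1N\sum_{n=1}^N\E|U_n(x)-U_n(0)| .
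\]
There are $c,C>0$ such that for all sufficiently large $|x|$,
\[
c|x|^{(2-\theta)/3}\le\liminf_{N\to\infty}\Sigma_N(x)\le\limsup_{N\to\infty}\Sigma_N(x)\le C|x|^{(2-\theta)/3}.
\]
\end{theorem}

Thus the longitudinal velocity averaged over a segment of length $\ell$ is of order $\ell^{-(1+\theta)/3}$.

The exponents are exact, but the range of $\theta$ is not the full predicted one in any fixed dimension. In low dimensions our $\theta_d$ is a small constant that we do not compute, and in high dimensions it approaches $2$ slowly. We do not treat positive viscosity, nor the existence of a scaling limit.

In Section~\ref{sec:induction} we set up the induction and reduce it to Proposition~\ref{prop:step}. That proposition is proved for small $\theta$ in Section~\ref{sec:small} and for large $d$ in Section~\ref{sec:large}. These two sections are independent of each other. Section~\ref{sec:proofs} completes the proofs of both theorems. Some lemmas of a general nature are collected in Section~\ref{sec:aux}.

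\section{Induction on scales}\label{sec:induction}

Subtracting $\alpha$ from $F^{\rm s}$, we assume from now on that $\alpha=0$. Define the gain over free flight by
\[
G^{s,t}(x,y)=\frac{|y-x|^2}{2(t-s)}-A^{s,t}(x,y),\qquad G_t=G^{0,t}(0,0).
\]
Then $\E G_t\le0$ and $\E G_t=o(t)$. The field $G^{s,t}$ depends only on the kicks at times in $[s,t)$. Shear invariance with affine $(a_k)$ shows that the law of the field $(x,y)\mapsto G^{s,t}(x+z,y+z')$ depends only on $t-s$. In particular, the value of $G^{s,t}$ at points independent of these kicks is a copy of $G_{t-s}$. For $s_0<\dots<s_j$,
\begin{equation}\label{eq:concat}
-A^{s_0,s_j}(x_0,x_j)\ge\sum_{i=1}^j\Bigl(G^{s_{i-1},s_i}(x_{i-1},x_i)-\frac{|x_i-x_{i-1}|^2}{2(s_i-s_{i-1})}\Bigr),
\end{equation}
with equality if the points $x_i$ lie on a minimizer. So $G_{jt}$ dominates a sum of $j$ independent copies of $G_t$.

Let $q_0$ be a large absolute constant, and let $q\ge q_0$ be an integer with $\chi\ge1/q$. For $\Lambda>0$ put
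\[
J=2^{q^2},\qquad m_t=\Lambda t^\chi,\qquad w_t=\sqrt{tm_t},\qquad\lambda_t=\frac d{2m_t}.
\]
We call powers of $2$ dyadic. Our induction hypothesis is
\begin{equation}\tag{$H_t$}
\E e^{-G_t/m_t}\le e,\qquad\E e^{dG_t/m_t}\le e^d .
\end{equation}
The first inequality implies $\E G_t\ge-m_t$.

\begin{theorem}\label{thm:H}
If $0<\theta<\theta_d$, then there is $\Lambda$ such that $(H_t)$ holds for all dyadic $t$.
\end{theorem}

For any $n_0$, Lemma~\ref{lem:finite} gives $(H_t)$ for $t\le n_0$ once $\Lambda$ is large. So we fix a dyadic $n>n_0$ and, until the end of Section~\ref{sec:large}, assume $(H_t)$ for all dyadic $t\le n/2$. The number $n_0$ is chosen after all other parameters except $\Lambda$, so that $n^\xi\ge r_0$ and all time scales below are integers. The number $\Lambda$ is chosen last and does not depend on $n$.

In this section, $C$ denotes absolute constants. A \emph{$t$-interval} is a set of times $I=[s,s+t)\subset[0,n)$ with $s\in t\Z$, and we write $G^I=G^{s,s+t}$. The $\sigma$-algebra generated by the kicks at times in a set $I$ is denoted by $\Fc_I$.

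\begin{lemma}\label{lem:cell}
For integers $t,t_1,t_2\ge1$ and $\varrho,\mu>0$,
\begin{equation}\label{eq:cell-general}
\E\exp\Bigl(\mu\sup_{|x|,|y|\le\varrho}G^{0,t}(x,y)\Bigr)\le e^{\mu h}\,\E e^{\mu G_{t_1+t+t_2}},
\end{equation}
where $h=-\E G_{t_1}-\E G_{t_2}+\varrho^2\bigl(\frac1{2t_1}+\frac2t+\frac1{2t_2}\bigr)$. If $t\le n/8$ is dyadic and $I$ is a $t$-interval, then
\[
X_I(z,z')=\sup\{G^I(x,y):\ |x-z|\le w_t,\ |y-z'|\le w_t\}
\]
satisfies
\begin{equation}\label{eq:cell}
\E e^{\lambda_tX_I(z,z')}\le e^{4d}.
\end{equation}
\end{lemma}

\bpf Let $(x,y)$ attain the supremum in~\eqref{eq:cell-general}. Apply~\eqref{eq:concat} to the points $0,x,y,0$ at times $-t_1,0,t,t+t_2$, and take the conditional expectation given $\Fc_{[0,t)}$. This bounds the supremum by $h+\E[G^{-t_1,t+t_2}(0,0)\mid\Fc_{[0,t)}]$. Jensen's inequality gives~\eqref{eq:cell-general}. For~\eqref{eq:cell}, take $t_1=t$, $t_2=2t$ and $\varrho=w_t$. Then $h\le6m_t$, and $(H_{4t})$ applies because $\lambda_t\le d/m_{4t}$.
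\epf

For a path $\gamma$ on $[0,jt]$, its kinetic action at scale $t$ is
\[
S_t=S_t(\gamma)=\frac1{2t}\sum_{k=1}^j|\gamma_{kt}-\gamma_{(k-1)t}|^2 .
\]

\begin{lemma}\label{lem:kinetic}
Let $t\le n/8$ be dyadic, let $s=jt\le n$, and let $\gamma$ be the minimizer for $G_s$. Then
\begin{equation}\label{eq:kinetic}
\E\exp\bigl(\lambda_t(G_s+S_t/2)\bigr)\le e^{Cdj}.
\end{equation}
If $s\le n/8$ is dyadic and $v\ge1$, then
\begin{equation}\label{eq:chain}
\Pp\Bigl\{\max_k|\gamma_k|>Cq\sqrt v\,w_s\Bigr\}\le2e^{-v}.
\end{equation}
\end{lemma}

\bpf Approximate each $\gamma_{kt}$ within $w_t$ by a point $z_k$ of the net from Lemma~\ref{lem:net}, with $z_0=0$. Equality in~\eqref{eq:concat} gives
\[
G_s+\frac{S_t}2\le\sum_{k=1}^j\Bigl(X_{[(k-1)t,kt)}(z_{k-1},z_k)-\frac{(|z_k-z_{k-1}|-2w_t)_+^2}{4t}\Bigr).
\]
Multiply by $\lambda_t$, exponentiate, and sum over all $z_1,\dots,z_j$. Independence in time, \eqref{eq:cell} and Lemma~\ref{lem:net} with $\vartheta=1/8$ give~\eqref{eq:kinetic}.

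By $(H_s)$ and~\eqref{eq:kinetic}, with probability at least $1-2e^{-v}$ we have $G_s\ge-2vm_s$ and $G_s+S_t/2\le C(s/t+v)m_t$ for all dyadic $t\le s$. Then every increment of $\gamma$ over a $t$-interval is at most
\[
\sqrt{2tS_t}\le C\sqrt{sm_t}+C\sqrt{vtm_s}.
\]
Each $\gamma_k$ is a sum of at most one such increment for each dyadic $t$. Summing over $t$ and using $\chi\ge1/q$, we get~\eqref{eq:chain}.
\epf

Unless stated otherwise, $\gamma$ now denotes the minimizer for $G_n$. For a $t$-interval $I=[s,s+t)$, put $g_I=G^I(\gamma_s,\gamma_{s+t})$. For any set of times $I$, let $\hat G_I$ be the value of $G_n$ when the potential is set to zero at times in $I$. It is $\Fc_{I^c}$-measurable.

\begin{lemma}\label{lem:erase}
Let $t\le n/8$ be dyadic and let $I$ be a $t$-interval. Then
\begin{equation}\label{eq:sandwich}
G'\le G_n-\hat G_I\le g_I,
\end{equation}
where $G'$ is a copy of $G_t$ independent of $\Fc_{I^c}$. Consequently,
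\begin{equation}\label{eq:erase}
\Pp\{\hat G_I\ge u\}\le2\,\Pp\{G_n\ge u-3m_t\},\qquad u\in\R.
\end{equation}
If $I$ is a union of two $t$-intervals, then $G_n-\hat G_I$ dominates a sum of two copies of $G_t$.
\end{lemma}

\bpf For the upper bound, replace $\gamma$ on $I$ by a straight segment. For the lower bounds, take the minimizer for $\hat G_I$, which is straight on each erased interval, and replace each straight piece by the true minimizer with the same endpoints. Finally, $\Pp\{G'<-3m_t\}\le e^{-2}$ by $(H_t)$.
\epf

The next lemma singles out a level that is not too negative, is reached with a probability that is not too small, and cannot be moved cheaply.

\begin{lemma}\label{lem:level}
Let $\lambda=d/(4m_{n/J})$. Let $x_*$ maximize $e^{\lambda x}\Pp\{G_n\ge x\}$, and put $p=\Pp\{G_n\ge x_*\}$. Then
\begin{equation}\label{eq:level}
x_*\ge-m_n/10,\qquad p\ge e^{-CJd},
\end{equation}
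and
\begin{equation}\label{eq:extremal}
\Pp\{G_n\ge x_*+y\}\le e^{-\lambda y}p,\qquad y\in\R.
\end{equation}
\end{lemma}

\bpf Let $t=n/J$. By~\eqref{eq:kinetic},
\begin{equation}\label{eq:apriori}
\E e^{2\lambda G_n}\le e^{CJd}.
\end{equation}
So the function to be maximized tends to zero at $\pm\infty$. It is upper semicontinuous, hence it has a maximum $\Theta=e^{\lambda x_*}p$, and~\eqref{eq:extremal} follows.

Let $n'=n-2t$, and let $X$ be the supremum of $G^{0,n'}(x,y)$ over $|x|,|y|\le w_t$. By~\eqref{eq:cell-general} with $t_1=t_2=t$, we have $\E e^{\lambda X}\le e^d\,\E e^{\lambda G_n}$. Sum over net points as in Lemma~\ref{lem:kinetic}, now with blocks of length $n'$, radius $w_t$ and $\vartheta=1/(8J)$. This gives
\[
\E e^{\lambda G_{jn'}}\le\bigl((CJ)^d\,\E e^{\lambda G_n}\bigr)^j,\qquad j\ge1.
\]
The left-hand side is at least $e^{\lambda\E G_{jn'}}=e^{-o(j)}$. Therefore $\E e^{\lambda G_n}\ge(CJ)^{-d}$. On the other hand, \eqref{eq:apriori} gives, for any $V>0$,
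\[
\E e^{\lambda G_n}\le\int_\R\min\bigl(e^u,\Theta,e^{CJd-u}\bigr)\,du\le e^{-V}+2V\Theta+e^{CJd-V}.
\]
Taking $V=C'Jd$ with $C'$ large, we obtain $\ln\Theta\ge-Cd\ln J$. Hence
\[
x_*\ge\lambda^{-1}\ln\Theta\ge-Cq^22^{-q}m_n\ge-m_n/10 .
\]
Finally, $\Theta^2=e^{2\lambda x_*}p^2\le e^{CJd}p$ by~\eqref{eq:apriori}, which gives the bound on $p$.
\epf

We now split the potential as in~\eqref{eq:split} with $r=n^\xi$. The following lemma is the only place in the induction where the decay rate of the correlations enters.

\begin{lemma}\label{lem:long}
Let $Y$ be the supremum of minus the action over a nonrandom set of paths defined on a subinterval of $[0,n]$, where the potential may be set to zero at some nonrandom times. Let $H\ge1$ and $\delta_H=3\sqrt{R(0)H}\,n^\chi$. For any $u$ and $\pi$, if
\[
\Pp\bigl\{\Pp(Y\ge u\mid\zeta)\ge\pi\bigr\}\ge e^{-H},
\]
then
\[
\Pp\bigl\{\Pp(Y\ge u-\delta_H\mid\zeta)\ge\pi\bigr\}\ge1-e^{-H}.
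\]
\end{lemma}

\bpf The sum of $\zeta$ along any path has variance at most $nr^{-\theta}R(0)=R(0)n^{2\chi}$. So a shift of $\zeta$ with Cameron--Martin norm at most $3\sqrt H$ changes the action of every path by at most $\delta_H$. Borell's inequality~\cite{Bor} states that if a set has Gaussian measure at least $\Phi(x)$, where $\Phi$ is the standard normal distribution function, then its enlargement by the Cameron--Martin ball of radius $h$ has measure at least $\Phi(x+h)$. Apply it with $x=-\sqrt{2H}$ and $h=3\sqrt H$.
\epf

Note that $\delta_H/m_n=3\sqrt{R(0)H}/\Lambda$ and $r/w_n=\Lambda^{-1/2}$. For fixed $H$, both ratios can be made as small as we wish, uniformly in $n$, by the choice of $\Lambda$.

\begin{proposition}\label{prop:step}
There are constants $c_d>0$, depending only on $d$, with the following property. Suppose that either
\begin{enumerate}[\rm(a)]
\item $q=q_0$ and $\chi\ge1/2-c_d$, or
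\item $d\ge2^{294q^5}$.
\end{enumerate}
If $n_0$ and $\Lambda$ are large enough, then
\[
\Pp\{G_n<x_*-m_n/10\}\le e^{-2J}.
\]
\end{proposition}

\bpf[Derivation of Theorem~\ref{thm:H} from Proposition~\ref{prop:step}] Case (a) holds for all small $\theta$. Since $\chi\ge(2-\theta)/6$, case (b) holds with $q=\lfloor(\log_2d/294)^{1/5}\rfloor$ whenever this number is at least $q_0$ and $\theta\le2-6/q$. This defines $\theta_d$.

Since $G_n$ dominates a sum of $J$ independent copies of $G_{n/J}$ and $2m_{n/J}\le m_n$, we have $\E e^{-2G_n/m_n}\le e^J$. By $\E G_n\le0$, the proposition and the Cauchy--Schwarz inequality,
\[
1\le\E e^{-G_n/m_n}\le e^{1/10-x_*/m_n}+e^{-J/2}.
\]
Together with~\eqref{eq:level}, this proves the first half of $(H_n)$. It also shows that $x_*\le m_n/5$. Since $\lambda\ge2d/m_n$, \eqref{eq:extremal} now gives $\E e^{dG_n/m_n}\le2e^{d/5}\le e^d$.
\epf

\section{Slowly decaying correlations}\label{sec:small}

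Here we prove Proposition~\ref{prop:step} in case (a). We assume $\chi\ge1/4$, and constants may depend on $d$.

Fix a small $\eta>0$, a dyadic $B\ge\max(8,\eta^{-2})$, and a dyadic $N\ge B$ that is large depending on $B$ and $d$. Put
\[
M=BN/8,\qquad L=4^M,\qquad K=8M^LB^2N .
\]
Choose $c_d\le1/4$ so that $K^{c_d}\le2$. Then
\begin{equation}\label{eq:sqrt}
\sqrt{t'/t}\le m_{t'}/m_t\le2\sqrt{t'/t},\qquad n/K\le t'\le t\le n.
\end{equation}
Write $\Gamma_I=G_n-\hat G_I$. The first lemma is a variant of the greedy lattice animal bound of~\cite{CGGK}.

\begin{lemma}\label{lem:third}
For dyadic $t\le n/8$, the average of $\E|\Gamma_I|^3$ over all $t$-intervals is at most $Cm_t^3$.
\end{lemma}

\bpf By~\eqref{eq:sandwich} and $(H_t)$, it suffices to bound the average of $\E(g_I)_+^3$. Let $j=n/t$. Since $\E G_n\ge-jm_t$, \eqref{eq:kinetic} gives $\E S_t\le Cjm_t$. So, for $\ell\ge1$, with probability at least $1-C\ell^{-2}$,
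\begin{equation}\label{eq:length}
\sum_{k=1}^j|\gamma_{kt}-\gamma_{(k-1)t}|\le\ell jw_t .
\end{equation}
Let $g_{(s)}$ be the $s$-th largest of the numbers $g_I$. Suppose that~\eqref{eq:length} holds and $g_{(s)}\ge um_t$. Then there are $s$ intervals $I$, each with a pair $z,z'\in d^{-1/2}w_t\Z^d$ such that $X_I(z,z')\ge um_t$. Moreover, the broken line from $0$ through these $2s$ points has length at most $5\ell jw_t$. There are at most $(C\ell j/s)^{(2d+1)s}$ choices of the intervals and the points. By~\eqref{eq:cell} and independence, each choice has probability at most $(e^{4d-ud/2})^s$. Taking $\ell=e^{u/12}$, we obtain
\[
\Pp\{g_{(s)}\ge um_t\}\le Ce^{-u/8},\qquad u\ge C\ln(Cj/s).
\]
Hence $\E(g_{(s)})_+^3\le Cm_t^3\ln^3(Cj/s)$, and the sum over $s$ is at most $Cjm_t^3$.
\epf

The minimum of $2^M$ independent Gaussian variables with variance $m_t^2$ is of order $-\sqrt M\,m_t$. The gain does much better.

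\begin{lemma}\label{lem:routes}
Let $t$ be dyadic with $n/(8M^L)\le t\le n/8$. The minimum of $2^M$ arbitrarily dependent copies of $G_t$ has expectation at least $-C\eta\sqrt M\,m_t$.
\end{lemma}

\bpf For $1\le i\le B$, let $x_i=4iw_te_1$. Let $Y_i$ be the supremum of minus the action over paths on $[t/B,t-t/B]$ that start and end at $x_i$ and stay within distance $w_t$ of $x_i$.

Concatenate the minimizers from $x_i$ to $x_i$ over blocks of length $s=t/N$. By $(H_s)$ and~\eqref{eq:sqrt}, their total gain is at least $-2Nm_s\ge-4\sqrt Nm_t$ with probability at least $1-e^{-N}$. Since $w_t\ge N^{5/8}w_s$, \eqref{eq:chain} shows that they all stay in the ball with probability at least $1-2Ne^{-cN^{5/4}}$. For large $N$, therefore,
\[
\Pp\{Y_i<-4\sqrt Nm_t\}\le2e^{-N}.
\]
By Markov's inequality, the conditional probability of this event given $\zeta$ is at most $4e^{-N}$ with probability at least $1/2$. Apply Lemma~\ref{lem:long} with $H=BN$, taking $\Lambda$ so large that $\delta_H\le m_t$. Outside an event of probability $Be^{-BN}$, we get
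\[
\Pp(Y_i<-5\sqrt Nm_t\mid\zeta)\le4e^{-N},\qquad1\le i\le B.
\]
For large $\Lambda$ the balls are at distance at least $r$ from each other. So the $Y_i$ are conditionally independent given $\zeta$, and
\[
\Pp\Bigl\{\max_iY_i<-5\sqrt Nm_t\Bigr\}\le Be^{-BN}+(4e^{-N})^B.
\]

It remains to connect the points $x_i$ to the origin at both ends. Each of the $2B$ connections has a gain distributed as $G_{t/B}$, which dominates a sum of $BN$ independent copies of $G_{t/(B^2N)}$. By the induction hypothesis and~\eqref{eq:sqrt}, this gain is at least $-4\sqrt Nm_t$ with probability at least $1-e^{-BN}$. The kinetic cost of two connections is at most $16B^3m_t\le\sqrt Nm_t$. Altogether, for large $N$,
\[
\Pp\{G_t<-14\sqrt Nm_t\}\le e^{-BN/2}.
\]
By the Cauchy--Schwarz inequality and $(H_t)$, the expected minimum is at least
\[
-14\sqrt Nm_t-2^MCe^{-BN/4}m_t\ge-15\sqrt Nm_t .
\]
Since $N=8M/B\le8\eta^2M$, the lemma follows.
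\epf

\begin{lemma}\label{lem:variance}
We have $\Var G_n\le C\sqrt\eta\,m_n^2$.
\end{lemma}

\bpf Let $G_n=\sum_{P}G_{[P]}$ be the orthogonal (Hoeffding) decomposition with respect to the independent kicks, indexed by sets of times $P$. For dyadic $t$, put
\[
V(t)=\sum_I\E\Var(G_n\mid\Fc_{I^c})=\sum_P\#\{I:\ I\cap P\ne\emptyset\}\,\E G_{[P]}^2,
\]
where $I$ runs over the $t$-intervals. Thus $V$ is nonincreasing and $V\ge\Var G_n$. Since $\hat G_I$ is $\Fc_{I^c}$-measurable, Lemma~\ref{lem:third} and~\eqref{eq:sqrt} give
\[
V(t)\le\sum_I\E\Gamma_I^2\le Cm_n^2,\qquad n/K\le t\le n/8 .
\]
So there is $t=n/(8M^i)$ with $0\le i<L$ such that $t'=t/M$ satisfies
\[
V(t')-V(t)\le Cm_n^2/L .
\]

Split a $t$-interval $I$ into $t'$-intervals $I_1,\dots,I_M$ and write
\[
G_n=\E[G_n\mid\Fc_{I^c}]+\sum_{j=1}^Mf_{I,j}+e_I,\qquad f_{I,j}=\E[G_n\mid\Fc_{I^c\cup I_j}]-\E[G_n\mid\Fc_{I^c}].
\]
The remainder $e_I$ is the sum of $G_{[P]}$ over the sets $P$ that meet at least two of the $I_j$. Hence
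\begin{equation}\label{eq:additive}
\sum_I\E e_I^2\le Cm_n^2/L,\qquad V(t)=\sum_{I,j}\E f_{I,j}^2+\sum_I\E e_I^2 .
\end{equation}

Take an independent copy of the kicks in $I$. On each $I_j$ we may use either the original or the copy. This gives $2^M$ potentials, all with the law of $F$ and with the same $\hat G_I$. By~\eqref{eq:sandwich} and Lemma~\ref{lem:routes}, the minimum of $\Gamma_I$ over these potentials has expectation at least $-C\eta\sqrt Mm_t$.

On the other hand, we may use on each $I_j$ the version with the smaller value of $f_{I,j}$. Given $\Fc_{I^c}$, the two values $f$ and $f'$ are independent and centered, so
\[
\E\min(f,f')=-\tfrac12\E|f-f'|\le-\tfrac12\E|f| .
\]
The remainder for the chosen potential is at most the sum of the absolute values of all $2^M$ remainders. Therefore
\[
\frac12\sum_{j=1}^M\E|f_{I,j}|\le C\eta\sqrt Mm_t+\E\Gamma_I+2^M\E|e_I| .
\]
Average over $I$. By Lemma~\ref{lem:third}, \eqref{eq:additive} and $L=4^M$, the last two terms contribute at most $Cm_t$. Since $M\ge\eta^{-2}$ and $m_t\le\sqrt Mm_{t'}$, the average of $\E|f_{I,j}|$ over $I$ and $j$ is at most $C\eta m_{t'}$.

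Next, $f_{I,j}$ is the conditional expectation of $\Gamma_{I_j}-\E[\Gamma_{I_j}\mid\Fc_{I_j^c}]$ given $\Fc_{I^c\cup I_j}$. By Lemma~\ref{lem:third}, the average of $\E|f_{I,j}|^3$ is at most $Cm_{t'}^3$. By the Cauchy--Schwarz inequality, the average of $\E f_{I,j}^2$ is at most $C\sqrt\eta\,m_{t'}^2$. Now~\eqref{eq:additive} and~\eqref{eq:sqrt} give $V(t)\le C\sqrt\eta\,m_n^2$.
\epf

\bpf[Proof of Proposition~\ref{prop:step} in case (a)] By~\eqref{eq:level} and Lemma~\ref{lem:variance}, we can choose $\eta$, depending only on $d$, so that
\[
\Pp\{|G_n-\E G_n|\ge m_n/20\}<\min(p,e^{-2J}).
\]
Then $x_*<\E G_n+m_n/20$, and the proposition follows.
\epf

\section{High dimensions}\label{sec:large}

Here we prove Proposition~\ref{prop:step} in case (b). Constants are absolute again. We reuse the letters $M,N,K$ and put
\begin{gather*}
M=J^{3q},\qquad N=M^{7q},\qquad K=N^{7q}=2^{147q^5},\\
\tau=n/M,\qquad T=n/N,\qquad t_0=n/K,\qquad\beta=d/N^2,\qquad\rho=w_n/N^2 .
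\end{gather*}
Our assumption is $d\ge K^2$. Since $1/q\le\chi\le1/2$, we have
\begin{equation}\label{eq:scales}
\begin{gathered}
M^{-1/2}\le\frac{m_\tau}{m_n}\le J^{-3},\qquad\frac{m_T}{m_n}\le M^{-7},\\
K^{-1/2}\le\frac{m_{t_0}}{m_n}\le N^{-7},\qquad d\le\lambda m_n\le dJ^{1/2}.
\end{gathered}
\end{equation}
All numerical comparisons below follow from~\eqref{eq:scales} for $q\ge q_0$. We call the $t_0$-intervals \emph{layers}.

\subsection{Regularity of the minimizer.}

\begin{lemma}\label{lem:regular}
There is an event $\Rc\subset\{G_n\ge x_*\}$ with $\Pp(\Rc)\ge p/2$ on which the following hold.
\begin{enumerate}[\rm(i)]
\item $tS_t\le Cnm_t$ for dyadic $t\le t_0$, and $\max_k|\gamma_k|\le Jw_n$.
\item $g_I\le CJm_t$ for all $t$-intervals $I$ with dyadic $t\in[t_0,n/8]$.
\item $|\gamma_{s'}-\gamma_s|^2\le C_1J(s'-s)m_{s'-s}$ for all $s,s'\in t_0\Z\cap[0,n]$ with $0<s'-s\le n/8$, where $C_1\ge1$ is absolute.
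\item $\Pp(G_n\ge x_*\mid\zeta)\le8p$.
\end{enumerate}
\end{lemma}

\bpf We remove from $\{G_n\ge x_*\}$ four events, each of probability at most $p/8$.

(i) By~\eqref{eq:kinetic} and~\eqref{eq:level}, we may assume that $G_n+S_t/2\le C(n/t+J)m_t$ for all dyadic $t\le n/8$. Since $G_n\ge-m_n$, this gives
\begin{equation}\label{eq:St}
tS_t\le C(n+Jt)m_t .
\end{equation}
Summing increments over scales, we get $\max_k|\gamma_k|\le Cq\sqrt Jw_n\le Jw_n$.

(ii) There are at most $2K$ intervals to consider. For each of them, the ball of radius $Jw_n$ is covered by $(5JK)^d$ balls of radius $w_t$. Since $\ln(5JK)\le J$, the claim follows from~\eqref{eq:cell}, \eqref{eq:level} and a union bound.

(iii) For the same intervals, $\lambda m_t\ge K$. So~\eqref{eq:erase} and~\eqref{eq:extremal} give
\[
\Pp\{\hat G_I\ge x_*+4m_t\}\le2e^{-K}p,
\]
and we may assume that $\hat G_I\le G_n+4m_t$ for all of them. Let a $2t$-interval $I$ have halves $I',I''$, with $t_0\le t\le n/16$, and let $\Delta',\Delta''$ be the increments of $\gamma$ over the halves. Straightening $\gamma$ on $I$, we get
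\[
\hat G_I\ge G_n-g_{I'}-g_{I''}+\frac{|\Delta'-\Delta''|^2}{4t}.
\]
By (ii), the mean velocity on either half differs from that on $I$ by at most $C\sqrt{Jm_t/t}$. By~\eqref{eq:St}, the mean velocity on each $(n/8)$-interval is at most $C\sqrt{Jm_n/n}$. Since $m_t/t$ decreases geometrically along dyadic $t$, the increment over any $t$-interval with $t_0\le t\le n/8$ is at most $C\sqrt Jw_t$. Finally, $[s,s')$ is a disjoint union of such intervals with at most two of each length.

(iv) Choose $H=CJd$ with $e^{-H}\le p/8$, and $\Lambda$ so large that $e^{\lambda\delta_H}\le2$. If (iv) failed with probability at least $e^{-H}$, then Lemma~\ref{lem:long} would give $\Pp\{G_n\ge x_*-\delta_H\}\ge4p$. This contradicts~\eqref{eq:extremal}.
\epf

\subsection{Random shears.}\label{sec:shear}

Let $\psi_0,\dots,\psi_n\in\R$ and $b\ge100\rho$ satisfy
\begin{equation}\label{eq:admissible}
b^2\sum_k(\psi_{k+1}-\psi_k)^2\le m_n .
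\end{equation}
Let $a$ be a centered Gaussian vector in $\R^d$ with covariance $(b^2/d)\,\mathrm{Id}$, independent of $(\omega,\zeta)$. Put
\[
\tilde F(k,x)=F(k,x-\psi_ka),\qquad\tilde\gamma_k=\gamma_k+\psi_ka,
\]
and define $\tilde\omega,\tilde\zeta$ in the same way. By shear invariance, $(\tilde\omega,\tilde\zeta)$ is a copy of $(\omega,\zeta)$ that is \emph{independent of $a$}. Also, $\tilde F(k,\tilde\gamma_k)=F(k,\gamma_k)$.

At a small cost in probability, we can confine $\tilde\gamma$ to one cell of a nonrandom family in each layer.

\begin{lemma}\label{lem:cells}
Let $\Ec\subset\Rc\cap\{|a|^2\le2b^2\}$ be an event. There are nonrandom sets $V_{j,i}\subset\R^d$ and points $z_{j,i}$, where $1\le j\le K$ and $i\in\N$, with the following properties. For each $j$, the sets $V_{j,i}$ are at distance at least $r$ from each other. For $c\in\N^K$, let $\Ec_c$ be the part of $\Ec$ on which, for every $j$,
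\[
\tilde\gamma_k\in V_{j,c_j}\text{ for all $k$ in the $j$-th layer},\qquad|\tilde\gamma_{(j-1)t_0}-z_{j,c_j}|\le\sqrt2\rho .
\]
Then the events $\Ec_c$ are disjoint and $\sum_c\Pp(\Ec_c)\ge e^{-\beta/4}\Pp(\Ec)$.
\end{lemma}

\bpf Let $W_j$ be the Gaussian width, as defined in Lemma~\ref{lem:partition}, of the $r$-neighborhood of the points of $\tilde\gamma$ in the $j$-th layer. Each such point differs from the first one by a sum of at most one increment over a $t$-interval for each dyadic $t<t_0$. For a standard Gaussian vector $g$ and any vectors $\Delta_i$,
\[
\E\max_i|\langle\Delta_i,g\rangle|\le\Bigl(\sum_i|\Delta_i|^2\Bigr)^{1/2}.
\]
So Minkowski's inequality gives
\[
\Bigl(\sum_jW_j^2\Bigr)^{1/2}\le r\sqrt{dK}+\sum_{t<t_0}\sqrt{2tS_t(\tilde\gamma)} .
\]
On $\Ec$, Lemma~\ref{lem:regular}(i) and~\eqref{eq:admissible} give $tS_t(\tilde\gamma)\le Cnm_t+Ctm_n\le Cnm_t$. For large $\Lambda$ it follows that $\sum_jW_j^2\le Cq^2nm_{t_0}$.

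Choose the cells at random as in Lemma~\ref{lem:partition}, independently in each layer. Given an outcome in $\Ec$, the required confinement has probability at least
\[
\exp\bigl(-CK-Cq^2dnm_{t_0}/\rho^2\bigr)\ge\exp\bigl(-CK-Cq^2dN^{-3}\bigr)\ge e^{-\beta/4}.
\]
By Fubini's theorem, some nonrandom choice of cells does at least as well.
\epf

Let $\omega_{j,i}$ be the restriction of $\tilde\omega$ to the $j$-th layer and the set $V_{j,i}$. These random elements are independent of each other and of $\tilde\zeta$.

We will use them as follows. Let $Y$ be a variable as in Lemma~\ref{lem:long}, computed for $\tilde F$. Suppose that on each $\Ec_c$ the supremum defining $Y$ includes a path with value at least $u$ that lies in the cells $V_{j,c_j}$ whenever the potential is on. Suppose also that for every nonempty set of layers $\Jc$ and every $c$,
\begin{equation}\label{eq:spread}
\Pp\Bigl(\bigcup_{c'=c\text{ on }\Jc}\Ec_{c'}\ \Big|\ \tilde\zeta,\ (\omega_{j,c_j})_{j\in\Jc}\Bigr)\le\eps .
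\end{equation}
Apply Lemma~\ref{lem:second} conditionally on $\tilde\zeta$, with $\Bc_c$ the event that the supremum restricted to paths in the cells $V_{j,c_j}$ is at least $u$. It gives
\begin{equation}\label{eq:transfer}
\Pp(Y\ge u\mid\tilde\zeta)\ge\frac{\mu}{\mu+2^K\eps},\qquad\mu=\Pp\Bigl(\bigcup_c\Ec_c\ \Big|\ \tilde\zeta\Bigr).
\end{equation}

To verify~\eqref{eq:spread}, we will show that the cells reveal information about $a$. We say that $a$ is \emph{generic} for a vector $\Delta$ if
\begin{equation}\label{eq:generic}
b^2/2\le|a|^2\le2b^2,\qquad|\langle a,\Delta\rangle|\le b^2/16 .
\end{equation}
The estimates that we need for this notion are in Lemma~\ref{lem:test}.

\subsection{The extremal level is not rare.}

Let $I_k=[(k-1)T,kT)$ for $1\le k\le N$, and put
\[
\pi_k=\Pp(\Rc\mid\zeta,\Fc_{I_k^c}),\qquad\Qq=\Pp(\,\cdot\mid\Rc).
\]
We call $k$ \emph{essential} if $\pi_k<e^{-\beta}$.

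\begin{lemma}\label{lem:pair}
If $2\le k'-k\le N/M$, then $\Qq\{k\text{ and }k'\text{ are essential}\}\le N^{-3}$.
\end{lemma}

\bpf Let $\Rc'$ be the part of $\Rc$ on which both indices are essential. Since $\pi_k$ is measurable with respect to the conditioning that defines it,
\begin{equation}\label{eq:miss}
\Pp(\Rc'\mid\zeta,\Fc_{I_k^c})\le e^{-\beta},
\end{equation}
and the same holds for $k'$.

Let $T'=(k'-k-1)T$ be the length of the gap between $I_k$ and $I_{k'}$. Let $\psi_s+s/n$ equal $0$ for $s\le kT$, equal $1$ for $s\ge(k'-1)T$, and be affine in between. Then $\psi_0=\psi_n=0$ and $\sum_s(\psi_{s+1}-\psi_s)^2\le1/T'$. Put
\[
D^2=6C_1JT'm_\tau,\qquad b^2=1152\,\beta D^2/d .
\]
By~\eqref{eq:scales}, we have $100\rho\le b\le D$, and~\eqref{eq:admissible} holds.

Consider the increments $\gamma_{s'}-\gamma_s$ with $s,s'\in t_0\Z\cap[(k-1)T,k'T]$. Here $|s'-s|\le\min(3T',2\tau)$, so on $\Rc$ they have norm at most $D$ by Lemma~\ref{lem:regular}(iii). Let $\Ec$ be the part of $\Rc'$ on which $a$ is generic for all of them. By Lemma~\ref{lem:test}, $\Pp(\Ec)\ge\Pp(\Rc')/2$. On $\Ec$, the action of $\tilde\gamma$ in $\tilde F$ exceeds the action of $\gamma$ in $F$ by at most
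\[
\frac{|a|^2}{2T'}+\frac{\langle a,\gamma_{(k'-1)T}-\gamma_{kT}\rangle}{T'}\le y:=\frac{2b^2}{T'} .
\]
By~\eqref{eq:scales},
\begin{equation}\label{eq:cheap}
\lambda y\le CJ^{-3/2}\beta\le\beta/4 .
\end{equation}

Take the cells from Lemma~\ref{lem:cells}. We check~\eqref{eq:spread} with $\eps=e^{-\beta}$.

Suppose first that $\Jc$ has no layer in $I_k$. Then the conditioning in~\eqref{eq:spread} is measurable with respect to $a$, $\zeta$ and $\Fc_{I_k^c}$, and~\eqref{eq:miss} gives the bound. The same applies to $I_{k'}$. This argument includes $\Jc=\emptyset$, so $\mu\le e^{-\beta}$.

Suppose now that $\Jc$ contains a layer $j$ in $I_k$ and a layer $j'$ in $I_{k'}$, starting at times $s$ and $s'$. Let $z=z_{j',c_{j'}}-z_{j,c_j}$, which is nonrandom. On the union in~\eqref{eq:spread},
\[
|(\gamma_{s'}-\gamma_s)+\kappa a-z|\le2\sqrt2\rho\le b/32,\qquad\kappa=1-\frac{s'-s}n\in[1/2,1].
\]
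So $a$ belongs to the set $\mathcal T(z)$ of Lemma~\ref{lem:test}. This has probability at most $e^{-\beta}$, and $a$ is independent of $(\tilde\omega,\tilde\zeta)$. Thus~\eqref{eq:spread} holds.

Apply~\eqref{eq:transfer} with $Y$ equal to $G_n$ computed for $\tilde F$. Taking expectations, we get
\[
\Pp\{G_n\ge x_*-y\}\ge2^{-K-1}e^\beta\,\E\mu\ge2^{-K-2}e^{3\beta/4}\Pp(\Rc').
\]
By~\eqref{eq:extremal} and~\eqref{eq:cheap}, the left-hand side is at most $e^{\beta/4}p$. Therefore
\[
\Qq(\Rc')\le2^{K+3}e^{-\beta/2}\le N^{-3},
\]
because $\beta\ge K^2/N^2$.
\epf

\begin{lemma}\label{lem:notrare}
We have $p\ge\exp(-dM^{-4})$.
\end{lemma}

\bpf We use the subadditivity of entropy~\cite[Chapter~4]{BLM} in the following form. If an event of probability $\pi$ is determined by $N$ independent variables, and $\pi_k$ is its conditional probability given all but the $k$-th, then $\ln(1/\pi)$ is at most the mean of $\sum_k\ln(1/\pi_k)$ on that event. Applying this conditionally on $\zeta$ and using Lemma~\ref{lem:regular}(iv), we get
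\begin{equation}\label{eq:han}
\ln\frac1{8p}\le\sum_{k=1}^N\E_\Qq h_k,\qquad h_k=\ln\frac1{\pi_k}.
\end{equation}

By Lemma~\ref{lem:regular}(ii) and~\eqref{eq:sandwich}, $\Rc$ is contained in the $\Fc_{I_k^c}$-measurable event $\{\hat G_{I_k}\ge x_*-CJm_T\}$. So $\pi_k$ vanishes outside this event. By~\eqref{eq:erase}, \eqref{eq:extremal} and~\eqref{eq:scales},
\[
\E_\Qq e^{h_k}=\frac{\Pp\{\pi_k>0\}}{\Pp(\Rc)}\le4e^{\lambda(CJ+3)m_T}\le e^{\beta_1},\qquad\beta_1=dM^{-6}.
\]
Since $h_k\le\beta+\beta_1\ONE_{\{k\text{ is essential}\}}+e^{h_k-\beta_1}$, the right-hand side of~\eqref{eq:han} is at most
\[
N\beta+\beta_1\E_\Qq\#\{k:\ k\text{ is essential}\}+N .
\]
By Lemma~\ref{lem:pair}, with $\Qq$-probability at least $1-1/N$, any $N/M$ consecutive indices include at most two essential ones. So the expected number of essential indices is at most $2M+1$. Hence
\[
\ln(1/p)\le\ln8+d/N+(2M+1)dM^{-6}+N\le dM^{-4}.
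\]
\epf

\bpf[Proof of Proposition~\ref{prop:step} in case (b)] We use one more shear, with
\[
\psi_k\equiv1,\qquad b^2=\tau m_\tau,\qquad D=Jw_n .
\]
Then $100\rho\le b\le D$ and $db^2/(1152D^2)\ge dM^{-2}$. Let $\Ec$ be the part of $\Rc$ on which $a$ is generic for all $\gamma_s$ with $s\in t_0\Z\cap[0,n]$. By Lemmas~\ref{lem:regular}(i) and~\ref{lem:test}, $\Pp(\Ec)\ge p/4$. Take the cells from Lemma~\ref{lem:cells}. Together with Lemma~\ref{lem:notrare}, it gives
\[
\E\mu\ge\exp(-2dM^{-4}).
\]
If $j\in\Jc$, then $a\in\mathcal T(z_{j,c_j})$ on the union in~\eqref{eq:spread}. So~\eqref{eq:spread} holds with $\eps=\exp(-dM^{-2})$.

Let $I=[0,\tau)\cup[n-\tau,n)$, and let $Y$ be $\hat G_I$ computed for $\tilde F$. Consider the path that equals $\tilde\gamma$ on $[\tau,n-\tau]$ and is joined to the origin by straight segments at both ends. By Lemma~\ref{lem:regular}(ii) and (iii), on $\Ec$ its value is at least
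\[
x_*-g_{[0,\tau)}-g_{[n-\tau,n)}-\frac{|\gamma_\tau+a|^2+|\gamma_{n-\tau}+a|^2}{2\tau}\ge x_*-CJm_\tau\ge x_*-\frac{m_n}{40}.
\]

We have $\mu\ge\E\mu/2$ with probability at least $\E\mu/2\ge e^{-d}$. On this event, \eqref{eq:transfer} gives
\[
\Pp(Y<x_*-m_n/40\mid\tilde\zeta)\le2^{K+1}\exp(2dM^{-4}-dM^{-2})\le e^{-4J}.
\]
Apply Lemma~\ref{lem:long} with $H=d$, taking $\Lambda$ so large that $\delta_H\le m_n/40$. We obtain
\[
\Pp\{\hat G_I<x_*-m_n/20\}\le e^{-4J}+e^{-d}.
\]
By Lemma~\ref{lem:erase}, $G_n-\hat G_I$ dominates a sum of two copies of $G_\tau$. By $(H_\tau)$ and~\eqref{eq:scales}, each copy is below $-m_n/40$ with probability at most $e^{1-J^3/40}$. The sum of these probabilities is less than $e^{-2J}$.
\epf

\section{The three exponents}\label{sec:proofs}

In this section, constants may depend on $d$, $\theta$ and the law of $F$.

\bpf[Proof of Theorem~\ref{thm:main}] \emph{Upper bounds.} Writing an arbitrary $t\ge1$ as a sum of distinct dyadic numbers and using~\eqref{eq:concat} and Theorem~\ref{thm:H}, we get $\E e^{-G_t/m_t}\le C$. If $t'\in(t,2t]$ is dyadic, then $G_{t'}$ dominates the sum of $G_t$ and an independent copy of $G_{t'-t}$. By Jensen's inequality, $\E e^{G_t/m_{2t}}\le C$. Thus
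\begin{equation}\label{eq:allt}
\E e^{c|G_t|/t^\chi}\le C,\qquad t\ge1.
\end{equation}
By~\eqref{eq:cell-general} with $t_1=t_2=t$, the same upper tail bound holds for the supremum of $G^{0,t}$ over any two balls of radius $2w_t$.

For arbitrary $n$, consider the nested partitions of $[0,n]$ by the points $\lfloor in2^{-j}\rfloor$, where $0\le j\le\lceil\log_2n\rceil$. The nonempty intervals of the $j$-th partition have lengths within a factor $2$ of $t=n2^{-j}$. Let $S_t$ be the kinetic action of $\gamma$ sampled at these points. Sum over net points as in Lemma~\ref{lem:kinetic}, starting from the fixed end $\gamma_n=0$. For both choices of $\Ac_n$, this gives
\begin{equation}\label{eq:kinetic-all}
\E\exp\bigl(c(-\Ac_n+S_t/2)/m_t\bigr)\le e^{Cn/t}.
\end{equation}
The case $j=0$, together with $\Ac_n\le-G_n$ and~\eqref{eq:allt}, proves~\eqref{eq:main1} and the upper bound in~\eqref{eq:main2}.

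As in the proof of~\eqref{eq:chain}, for $v\ge1$ we have $tS_t\le Cnm_t+Cvtm_n$ for all $j$ with probability at least $1-Ce^{-v}$. Each $\gamma_k$ is a sum of at most one increment from each partition, up to sign. Summing over $j$ proves~\eqref{eq:main3}.

\emph{Lower bounds.} Let $\mu_k$ be the law of $\gamma_k$, and let $\gamma'$ be an independent copy of $\gamma$. Put
\[
Y=\sum_{k=0}^{n-1}\int F^{\rm g}(k,y)\,\mu_k(dy),\qquad h(k,\cdot)=R*\mu_k .
\]
Then $F=F^\perp+Yh/\Var Y$ with $F^\perp$ independent of $Y$. Given $F^\per p$, the minimum $\Ac_n$ is a Lipschitz function of $Y$, and its derivative equals $\sum_kh(k,\gamma_k)/\Var Y$ almost everywhere. Gaussian integration by parts gives
\[
\operatorname{Cov}(\Ac_n,Y)=\sum_k\E R(\gamma_k-\gamma'_k)=\Var Y .
\]
By the Cauchy--Schwarz inequality, $\Var\Ac_n\ge\Var Y$. Hence, for every $w>0$,
\[
\Var\Ac_n\ge cn(1+w)^{-\theta}\,\Pp\Bigl\{\max_k|\gamma_k|\le w\Bigr\}^2 .
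\]
Recall that $1-\theta\xi=2\chi$. Taking $w=Cn^\xi$ and using~\eqref{eq:main3}, we get the lower bound in~\eqref{eq:main2}. Taking $w=\eps n^\xi$ and using the upper bound in~\eqref{eq:main2}, we get~\eqref{eq:main4}.
\epf

\bpf[Proof of Theorem~\ref{thm:rough}] The field $U_n$ is stationary in space. Put $a_n=\E U_n(0)$. By~\eqref{eq:main1}, $|a_n|\le Cn^\chi$. So for fixed $t$, the Ces\`aro averages in $n$ of $a_n-a_{n+t}$ tend to zero.

\emph{Upper bound.} Continue the better of the minimizers for $U_n(0)$ and $U_n(x)$ to the point $0$ at time $n+t$. This gives
\[
a_{n+t}\le\E\min\{U_n(0),U_n(x)\}+\frac{|x|^2}{2t}+Ct^\chi .
\]
The expectation on the right equals $a_n-\frac12\E|U_n(x)-U_n(0)|$. Average in $n$ and take $t=\lceil|x|^{1/\xi}\rceil$. Since $2-1/\xi=\chi/\xi$, the upper bound follows.

\emph{Lower bound.} Let $\gamma^x$ be the minimizer for $U_n(x)$. We first estimate its displacement near the endpoint. For $1\le k\le n$, put
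\[
\hat U=\min_y\Bigl\{U_{n-k}(y)+\frac{|y|^2}{4k}\Bigr\}.
\]
Continuing from the minimizing $y$ for time $2k$, we get $a_{n+k}\le\E\hat U+Ck^\chi$. On the other hand,
\[
U_n(0)\ge\hat U+\frac{|\gamma^0_{n-k}|^2}{8k}-\sup_y\Bigl\{G^{n-k,n}(y,0)-\frac{|y|^2}{8k}\Bigr\}.
\]
The supremum has expectation at most $Ck^\chi$, by the sum over net points that gave~\eqref{eq:kinetic-all}. Therefore
\begin{equation}\label{eq:local}
\E|\gamma^x_{n-k}-x|^2=\E|\gamma^0_{n-k}|^2\le Ck^{2\xi}+8k(a_n-a_{n+k}).
\end{equation}

Choose $\eps_0>0$ and $L$ so that $R(y)\ge\frac34R(0)$ for $|y|\le\eps_0$ and $R(y)\le\frac14R(0)$ for $|y|\ge L-\eps_0$. Split the potential as in~\eqref{eq:split} with $r=|x|/L$. For a small constant $\eps>0$, put
\[
t=\lfloor(\eps r)^{1/\xi}\rfloor,\qquad\sigma^2=tr^{-\theta}R(0),\qquad Z=\frac1\sigma\sum_{k=1}^t\zeta(n-k,x),
\]
where $n\ge t$. Then $Z$ is standard normal, and $\sigma\ge c|x|^{(2-\theta)/3}$ for large $|x|$. With the part of $F$ independent of $Z$ held fixed, $\Delta=U_n(x)-U_n(0)$ is a Lipschitz function of $Z$, and almost everywhere
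\[
\partial_Z\Delta=\frac{r^{-\theta}}\sigma\sum_{k=1}^t\Bigl(R\Bigl(\frac{\gamma^x_{n-k}-x}r\Bigr)-R\Bigl(\frac{\gamma^0_{n-k}-x}r\Bigr)\Bigr)\ge\sigma\Bigl(\frac12-\frac32\nu\Bigr).
\]
Here $\nu$ is the fraction of $k\le t$ for which $|\gamma^x_{n-k}-x|$ or $|\gamma^0_{n-k}|$ exceeds $\eps_0r$. By~\eqref{eq:local}, the upper limit of the Ces\`aro averages of $\E\nu$ is at most $C\eps^2$.

The function $f(z)=e^{z^2/2}\int_{|z|}^\infty e^{-s^2/2}ds$ satisfies $0<f\le\sqrt{\pi/2}$ and $\E f(Z)=\sqrt{2/\pi}$. Integration by parts gives
\[
\E|\Delta|\ge\E[\Delta\operatorname{sgn}Z]=\E[f(Z)\,\partial_Z\Delta]\ge\sigma\Bigl(\frac13-2\E\nu\Bigr).
\]
It remains to average in $n$ and choose $\eps$ small.
\epf

\section{Auxiliary lemmas}\label{sec:aux}

\begin{lemma}\label{lem:finite}
Almost surely, the minima defining $A^{s,t}$ and $U_n$ are attained and are continuous in the endpoints. There are $c,C>0$, depending on $d$ and the law of $F$, such that $\E e^{c|A^{0,t}(0,0)|}\le C^t$ for all $t\ge1$.
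\end{lemma}

\bpf The supremum of $|F(k,\cdot)|$ over a unit cube has an exponential moment. By the Borel--Cantelli lemma, $F(k,x)$ grows at most logarithmically in $x$. So the action is continuous and coercive, which proves the first claim. The constant path gives $\E e^{cA^{0,t}(0,0)}\le C^t$. To bound $\E e^{-cA^{0,t}(0,0)}$, sum over the sequences of unit cubes that a path can visit. Independence in time bounds this sum by
\[
\Bigl(C\sum_{z\in\Z^d}e^{-c(|z|-\sqrt d)_+^2/2}\Bigr)^t .
\]
\epf

\begin{lemma}\label{lem:net}
Let $w>0$, and let $\mathcal N\ni0$ be a maximal subset of $\R^d$ with pairwise distances at least $w$. The balls of radius $w$ around its points cover $\R^d$, and a ball of radius $\varrho$ contains at most $(1+2\varrho/w)^d$ of its points. For $z\in\R^d$ and $0<\vartheta\le1$,
\[
\sum_{z'\in\mathcal N}\exp\bigl(-\vartheta d\,(|z'-z|-2w)_+^2/w^2\bigr)\le(C/\vartheta)^d
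\]
with an absolute constant $C$.
\end{lemma}

\bpf The first claim follows from maximality, and the second from a comparison of volumes. The sum is at most
\[
\sum_{j\ge0}(2j+7)^de^{-\vartheta dj^2}\le\Bigl(\sum_{j\ge0}(2j+7)e^{-\vartheta j^2}\Bigr)^d .
\]
\epf

The next construction is a Gaussian version of the random partitions used in~\cite{AI}. It is closely related to the Poisson coupling of~\cite{AS}.

\begin{lemma}\label{lem:partition}
For $\rho,r>0$ there are random sets $V_i\subset\R^d$, at distance at least $r$ from each other, and random points $z_i$, $i\in\N$, with the following property. Let $\Gamma\subset\R^d$ be finite, let $x_0\in\Gamma$, and let $\Gamma^+$ be the closed $r$-neighborhood of $\Gamma$. Define its Gaussian width by
\[
W=\E\max_{y\in\Gamma^+}\langle y-x_0,g\rangle,
\]
where $g$ is a standard Gaussian vector. Then, with an absolute constant $C$,
\[
\Pp\bigl\{\Gamma\subset V_i\text{ and }|z_i-x_0|\le\sqrt2\rho\text{ for some }i\bigr\}\ge\exp(-C-CdW^2/\rho^2).
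\]
\end{lemma}

\bpf Let $\ell=\rho/\sqrt d$ and $\varphi(x)=e^{-|x|^2/(2\ell^2)}$. Let $(z_i,u_i)$ be a Poisson process on $\R^d\times(0,\infty)$ with Lebesgue intensity. Let $V_i$ consist of those $x$ for which
\[
u_i/\varphi(y-z_i)<u_{i'}/\varphi(y-z_{i'})\qquad\text{whenever }|y-x|\le r,\ i'\ne i .
\]
These sets are at distance at least $r$ from each other.

We may assume that $x_0=0$. Let $\varphi_-(z)$ and $\varphi_+(z)$ be the minimum and the maximum of $\varphi(y-z)$ over $y\in\Gamma^+$. If $u_i/\varphi_-(z_i)<u_{i'}/\varphi_+(z_{i'})$ for all $i'\ne i$, then $\Gamma\subset V_i$, and at most one $i$ has this property. By the Mecke formula, the probability in question is at least
\[
\int_{|z|\le\sqrt2\rho}\int_0^\infty\exp\Bigl(-\frac u{\varphi_-(z)}\int\varphi_+\Bigr)du\,dz=\frac{\int_{|z|\le\sqrt2\rho}\varphi_-}{\int\varphi_+}.
\]
Put $h(g)=\max_{y\in\Gamma^+}\langle y,g\rangle\ge0$ and $\varrho=\max_{y\in\Gamma^+}|y|$. Then $\varrho\le\sqrt{2\pi}\,W$, and $h$ is $\varrho$-Lipschitz. Substitute $z=\ell g$. Gaussian concentration~\cite[Chapter~5]{BLM} gives
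\[
\frac{\int\varphi_+}{\int\varphi}\le\E e^{h(g)/\ell}\le e^{W/\ell+\varrho^2/(2\ell^2)}.
\]
Since $\Pp\{|g|^2\le2d\}\ge1/2$, Jensen's inequality gives
\[
\frac{\int_{|z|\le\sqrt2\rho}\varphi_-}{\int\varphi}\ge\E\bigl[e^{-h(-g)/\ell-\varrho^2/(2\ell^2)};\ |g|^2\le2d\bigr]\ge\tfrac12e^{-2W/\ell-\varrho^2/(2\ell^2)}.
\]
The ratio of the two bounds is at least $\exp(-C-CW^2/\ell^2)$.
\epf

\begin{lemma}\label{lem:second}
Let $\omega_{j,i}$, $1\le j\le K$, $i\in\N$, be independent random elements. For $c\in\N^K$ and $\Jc\subset\{1,\dots,K\}$, let $\mathcal G_{c,\Jc}$ be the $\sigma$-algebra generated by $(\omega_{j,c_j})_{j\in\Jc}$, and write $\mathcal G_c$ if $\Jc$ is the whole set. Let $\Ec_c$ be disjoint events, and let $\Ec_c\subset\Bc_c\in\mathcal G_c$. Suppose that
\[
\Pp\Bigl(\bigcup_{c'=c\text{ on }\Jc}\Ec_{c'}\ \Big|\ \mathcal G_{c,\Jc}\Bigr)\le\eps
\]
for all $c$ and all nonempty $\Jc$. Then, with $\mu=\sum_c\Pp(\Ec_c)$,
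\[
\Pp\Bigl(\bigcup_c\Bc_c\Bigr)\ge\frac\mu{\mu+2^K\eps}.
\]
\end{lemma}

\bpf Put $f_c=\Pp(\Ec_c\mid\mathcal G_c)$ and $Z=\sum_cf_c$. Then $\E Z=\mu$, and $Z$ vanishes outside $\bigcup_c\Bc_c$. If $c$ and $c'$ agree exactly on $\Jc$, then $f_c$ and $f_{c'}$ are conditionally independent given $\mathcal G_{c,\Jc}$. Hence
\[
\E f_cf_{c'}=\E\bigl[\Pp(\Ec_c\mid\mathcal G_{c,\Jc})\,\Pp(\Ec_{c'}\mid\mathcal G_{c,\Jc})\bigr].
\]
The pairs with $\Jc=\emptyset$ contribute at most $\mu^2$ to $\E Z^2$. For each nonempty $\Jc$, summing first over $c'$ gives a contribution of at most $\eps\mu$. So $\E Z^2\le\mu^2+2^K\eps\mu$, and the claim follows from $\Pp\{Z>0\}\ge(\E Z)^2/\E Z^2$.
\epf

\begin{lemma}\label{lem:test}
Let $0<b\le D$, and let $a$ be a centered Gaussian vector with covariance $(b^2/d)\,\mathrm{Id}$. Given $k$ vectors of norm at most $D$, the probability that $a$ fails to be generic for at least one of them, in the sense of~\eqref{eq:generic}, is at most
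\[
\frac8d+2k\exp\Bigl(-\frac{db^2}{512D^2}\Bigr).
\]
For $z\in\R^d$, let $\mathcal T(z)$ be the set of vectors $a$ for which there are $\Delta\in\R^d$ and $\kappa\in[1/2,1]$ such that $|\Delta|\le D$, $a$ is generic for $\Delta$, and $|\Delta+\kappa a-z|\le b/32$. Then
\[
\Pp\{a\in\mathcal T(z)\}\le\exp\Bigl(-\frac{db^2}{1152D^2}\Bigr).
\]
\end{lemma}

\bpf The first claim follows from Chebyshev's inequality for $|a|^2$, whose variance is $2b^4/d$, and from the Gaussian tail bound for $\langle a,\Delta\rangle$. If $a\in\mathcal T(z)$, then $|z|\le3D$ and
\[
\langle a,z\rangle\ge\frac{b^2}4-\frac{b^2}{16}-\frac{\sqrt2\,b^2}{32}\ge\frac{b^2}8 .
\]
For fixed $z$ with $|z|\le3D$, the variable $\langle a,z\rangle$ is centered Gaussian with variance at most $9b^2D^2/d$. This gives the second claim.
\epf

\end{document}
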